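\documentclass[12pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm,amscd}
\theoremstyle{plain}
\newtheorem{theo}{Theorem}[subsection]
\newtheorem{pr}[theo]{Proposition}
\newtheorem{lem}[theo]{Lemma}
\newtheorem{coro}[theo]{Corollary}
\newtheorem*{mainth}{Theorem}
\theoremstyle{remark}
\newtheorem{rema}[theo]{Remark}
\theoremstyle{definition}
\newtheorem{defi}[theo]{Definition}
\newtheorem*{notat}{Notation}

\newcommand\s{\mathbb{S}}\newcommand\z{\mathbb{Z}}\newcommand\q{\mathbb{Q}}
\newcommand\cA{\mathcal{A}}\newcommand\cB{\mathcal{B}}\newcommand\cC{\mathcal{C}}
\newcommand\cE{\mathcal{E}}\newcommand\cG{\mathcal{G}}\newcommand\cK{\mathcal{K}}
\newcommand\cP{\mathcal{P}}\newcommand\cV{\mathcal{V}}\newcommand\cW{\mathcal{W}}
\newcommand\cX{\mathcal{X}}\newcommand\cY{\mathcal{Y}}
\newcommand\id{\mathrm{id}}\newcommand\op{^{op}}\newcommand\tq{\widetilde{Q}}
\DeclareMathOperator\Hom{Hom}\DeclareMathOperator\Perf{Perf}
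\DeclareMathOperator\Ind{Ind}\DeclareMathOperator\Cone{Cone}
\DeclareMathOperator\Arr{Arr}\DeclareMathOperator\HH{HH}
\DeclareMathOperator\THH{THH}

\begin{document}
\title{Null compactifications and gluing; a smooth and proper category
over the sphere spectrum that is not of Tate type}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We construct a smooth and proper stable $\infty$-category $\cC$ over the sphere
spectrum $\s$ whose rational Hochschild homology is non-zero in degrees $1$ and
$-1$. Thus a smooth and proper noncommutative scheme over $\s$ need not be of
Tate type. No primes are inverted in the construction. The group $K_{-1}(\cC)$
contains an element that has infinite order after base change to any field.

Our main tool is the notion of a {\it null compactification} of a ring spectrum:
this is a smooth categorical compactification that induces zero on $K_0$. We
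construct null compactifications of the free algebras on generators of degrees
$2$ and $-2$, remove the origin from each of them, and glue the results. The
obstruction to gluing is a certain Whitehead torsion; we prove that it vanishes.
\end{abstract}

\tableofcontents

\section*{Introduction}

The goal of this paper is to show that smooth and proper categories over the
sphere spectrum $\s$ can have rational homology outside of degree $0$.

Such a category has the form $\cC=\Perf\Lambda$, where the ring spectrum
$\Lambda$ is finite as a spectrum and perfect as a $\Lambda$-bimodule. It yields
a smooth and proper differential graded category $\cC_k$ over every commutative
ring $k$. The familiar examples are the categories with full exceptional
collections and their admissible subcategories. All of them are {\it of Tate
type}, i.e., $\HH_n(\cC_\q)=0$ for $n\neq 0$. (For a smooth projective variety
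this condition says that $h^{p,q}=0$ for $p\ne q$.) Good reduction at all primes
is already a strong condition on a variety (see \cite{Fo}), and descent from $\z$
to $\s$ imposes further conditions on a category (cf. \S3 of \cite{Ma}). So one
asks:
\begin{center}
{\it is every smooth and proper category over $\s$ of Tate type?}
\end{center}
I know this question as folklore, with an attribution to Kontsevich; I cannot
point to a printed source for it. We answer it in the negative.

\begin{mainth}
There exists a smooth and proper category $\cC$ over $\s$ with the following
properties.

1. For any field $k$ the space $\HH_n(\cC_k)$ is one-dimensional for $n=\pm1$ and
is zero for $|n|\ge 2$.

2. There is an element of $K_{-1}(\cC)$ whose image in $K_{-1}(\cC_k)$ has
infinite order for any field $k$.
\end{mainth}

The idea is as follows. Consider the rings $R=\s[x]$ and $R'=\s[y]$ with
$\deg x=-2$ and $\deg y=2$. Gluing them along $A=\s[x^{\pm1}]$, $y=x^{-1}$, one
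obtains a graded projective line. We replace its two charts by other smooth
categories $\cV$ and $\cW$. They also localize to $\Perf A$, but all of their
objects have zero class in $K_0(A)$. In the Mayer--Vietoris sequence for the glued
category the class of $A$ then survives in degree $-1$.

The category $\cW$ comes from a quiver with three vertices. The direct analogue
of this construction is not available for $\cV$, since the quiver forces the
degree of the generator to be $2$. We change this degree by attaching cells in
blocks whose two 'sides' have zero Euler characteristic. As a result the origin
ceases to be orthogonal to the boundary. The failure is measured by a functor
$Q$, the {\it discrepancy}, and the gluing has to be corrected by a lift of $Q$
to $\cW$. The possible obstruction to this lift lies in $K_1(R\op\otimes R)$.
Since $R$ is not connective, this group is not controlled by $\pi_0$; so we keep
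track of Whitehead torsion throughout the construction.

Let us say what we take from earlier work. The quiver of \S\ref{sG} is due to
Bondal; see \cite{Ku}, and \cite{BD} for its relation to the nodal cubic. The
idea of converting a relation in $K_0$ into a cell structure and a
compactification by means of Thomason's theorem \cite{Th} is due to Efimov
\cite{Ef}, who works over a field. Our $Q$ is a version in families of the
asphericity of a spherelike object introduced in \cite{HKP}. Pascaleff and
Sibilla \cite{PS} describe Fukaya categories of closed surfaces by gluing along
localizations; their categories are $2$-periodic, and hence are not proper in
our sense. The $K$-theory of such pullbacks is treated in \cite{Ta}. Lastly, over
a field there are two related problems: Orlov's question whether every smooth
and proper category is admissible in the derived category of a smooth projective
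variety \cite{Or}, and the conjectural vanishing of negative $K$-groups of smooth
and proper categories (see \S4 of \cite{Bl}). The categories $\cC_k$ give negative
answers to both; yet our concern here is the existence of an example over $\s$.

The paper is organized as follows.

Section \ref{sprel} collects the facts on quotient functors, one-point
extensions, and free algebras that we need.

In section \ref{sG} we define null compactifications and construct one for $R'$.

In section \ref{scell} we pass from $R'$ to $R$, and prove that the
compactification obtained is {\it simple} (i.e., its torsion vanishes).

In section \ref{sdisc} we define the discrepancy and prove that its class in
$K_0$ is zero.

In section \ref{sglue} we construct $\cC$ and prove that it is smooth and proper.

In section \ref{sinv} we compute the invariants of $\cC$ and list some
consequences.

\begin{notat}
A {\it category} is a small idempotent complete stable $\infty$-category, and
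functors are exact; large categories will only occur as categories of
ind-objects, modules, or diagrams. A {\it ring} is an $E_1$-ring spectrum, and
modules are right ones. $\Hom$ denotes the mapping spectrum. Degrees are
homological, and $[1]$ is the suspension. For a finite spectrum $U$ we write
$U^\vee$ for its dual and $\chi(U)$ for its Euler characteristic. For a category
$\cX$ and a field $k$ we set $\cX_k=\cX\otimes\Perf k$; its Hochschild homology
is taken over $k$.

For a set $Z$ of objects of $\cX$, $\langle Z\rangle$ is the thick subcategory
generated by $Z$, and $Z^\perp\subset\Ind\cX$ is the right orthogonal of $Z$. The
extension of a functor $F:\cX\to\cY$ to ind-objects is denoted by $F$ also; $F_*$
is its right adjoint (which preserves colimits).

We identify $\Ind(\cX\op\otimes\cY)$ with the category of colimit-preserving
functors $\Ind\cX\to\Ind\cY$; such a functor is {\it compact} if it belongs to
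$\cX\op\otimes\cY$. We write $X\boxtimes Y$ for the functor $\Hom(X,-)\otimes Y$.
Thus $\Hom(X\boxtimes Y,N)=\Hom(Y,NX)$. For functors $a:\cX\to\cX'$ and
$b:\cY\to\cY'$ we have $(a\op\otimes b)(N)=bNa_*$; in particular, $bNa_*$ is
compact if $N$ is.

$\cX$ is {\it proper} if all of its mapping spectra are finite, and {\it smooth}
if $\id_\cX$ is compact. If $\cX$ is smooth then every functor $\cX\to\cY$ is
compact, and any $M\in\Ind\cX$ such that $\Hom(X,M)$ is finite for all $X\in\cX$
belongs to $\cX$. If $\cX$ is proper then compact functors send $\cX$ into $\cY$.
For a ring $T$ we set $T^e=T\op\otimes T$, so that
$\Perf T^e=(\Perf T)\op\otimes\Perf T$.
\end{notat}

\section{Quotient functors, extensions, and free algebras}\label{sprel}

In \S\ref{squot} we recall standard properties of Verdier quotients. In
\S\ref{sext} we describe how to adjoin an exceptional object to a category. In
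\S\ref{sfree} we introduce our rings and a criterion for a spectrum to be finite.

\subsection{Quotient functors: reminder}\label{squot}

\begin{defi}
$F:\cX\to\cY$ is a {\it quotient functor} if it identifies $\cY$ with the
idempotent completion of the Verdier quotient of $\cX$ by $\ker F$.
Equivalently, $F_*$ is fully faithful and its image is $(\ker F)^\perp$.
\end{defi}

For a set of objects $Z$ we denote by $\cX\to\cX/Z$ the quotient functor with
kernel $\langle Z\rangle$; so $\Ind(\cX/Z)=Z^\perp$. The following facts can be
found in \cite{Ne}, \cite{Th}, \cite{BGT}, and Appendix A of \cite{CDH} (where
quotient functors are called Karoubi projections).

\begin{pr}\label{pquot}
I. A strictly full triangulated subcategory of $\cX$ whose closure under retracts
is $\cX$ contains every object whose class in $K_0(\cX)$ is zero.

II. Let $F:\cX\to\cY$ be a quotient functor.

1. Any $Y\in\cY$ of class zero in $K_0(\cY)$ (e.g., $Y=Y_0\oplus Y_0[1]$) lies in
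the essential image of $F$. Any morphism from such a $Y$ to $FX$ is the image of a
morphism $X'\to X$ with $FX'\simeq Y$.

2. $F\op$ and $F\otimes\id_\cE$ are quotient functors, with kernels $(\ker F)\op$
and $(\ker F)\otimes\cE$. Any pullback of $F$ is a quotient functor.

3. Non-connective $K$-theory and Hochschild homology convert
$\ker F\to\cX\to\cY$ into a fibre sequence.

4. If $\cX$ is smooth then $\cY$ is (since $F\circ\id_\cX\circ F_*=\id_\cY$).
\end{pr}

\subsection{One-point extensions}\label{sext}

Let $C$ be an object of a category $\cP$. Consider the triples $(M,L,\lambda)$,
where $M\in\Ind\cP$, $L$ is a spectrum, and $\lambda:L\to\Hom(C,M)$. The triple
$iX=(X,0,0)$, $X\in\cP$, corepresents $\Hom(X,M)$, and $E=(C,\s,\id_C)$
corepresents $L$. So these triples are compact generators; we denote the category
of compact triples by $\cP[C]$.

The functor $i:\cP\to\cP[C]$ is a full embedding. We have $\Hom(E,E)=\s$,
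$\Hom(E,iX)=0$, and $\Hom(iX,E)=\Hom(X,C)$; hence $\cP[C]$ is proper if $\cP$ is.
There is a canonical morphism $iC\to E$, with cone $E^\circ=(0,\s,0)$. Any triple
fits into a natural pushout square
\begin{equation}\label{epush}
\begin{CD}
L\otimes iC@>>> iM\\ @VVV @VVV\\ L\otimes E@>>>(M,L,\lambda).
\end{CD}
\end{equation}
Thus we obtain a triangle of functors
\begin{equation}\label{etri}
ii_*\to\id_{\cP[C]}\to E\boxtimes E^\circ .
\end{equation}
Given a functor $c:\cP\to\cE$ and a morphism $cC\to D$ in $\cE$, the formula
$(M,L,\lambda)\mapsto cM\sqcup_{L\otimes cC}L\otimes D$ extends $c$ to $\cP[C]$ and
sends $iC\to E$ to $cC\to D$.

\begin{lem}\label{lfinrank}
Let $\cK$ be proper and $\Phi\in\cK\op\otimes\cE$. Then there exist a proper
category $\cE_0$, a functor $c:\cE_0\to\cE$, and $\Phi_0\in\cK\op\otimes\cE_0$ such
that $\Phi$ is a retract of $c\Phi_0$.
\end{lem}
\begin{proof}
$\Phi$ is a retract of an iterated extension of objects $K\boxtimes D$. So it
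suffices to show that the fibre of any morphism $f:c\Phi_0\to K\boxtimes D$ again
has the form $c'\Phi_0'$.

Let $C\in\cE_0$ be the image of $\Phi_0$ under the functor
$K'\boxtimes D'\mapsto\Hom(K,K')^\vee\otimes D'$. Then
$\Hom(c\Phi_0,K\boxtimes D)=\Hom(cC,D)$, naturally in $(\cE,c,D)$. The morphism
$cC\to D$ corresponding to $f$ extends $c$ to the proper category $\cE_0[C]$, and
$f$ is the image of the morphism $i\Phi_0\to K\boxtimes E$ corresponding to
$iC\to E$.
\end{proof}

\subsection{Free algebras; a finiteness criterion}\label{sfree}

For a finite spectrum $V$ let $T=T(V)=\bigoplus_{n\ge0}V^{\otimes n}$. A
$T$-module is a spectrum $M$ with a map $M\otimes V\to M$. We consider $\s$ as a
module via the augmentation. The bimodule $T$, i.e., the functor $\id_{\Perf T}$,
has the standard resolution
\begin{equation}\label{eres}
T\otimes V\otimes T\to T\otimes T\to T .
\end{equation}

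Set $R=T(\s[-2])=\s[x]$ and $R'=T(\s[2])=\s[y]$. An $R$-module on which $x$ acts
invertibly is the same thing as an $R'$-module on which $y$ acts invertibly. These
are the modules over a ring $A$ whose underlying spectrum is
$\bigoplus_{n\in\z}\s[2n]$. We obtain quotient functors
$$j:\Perf R\to\cA:=\Perf A\quad\text{and}\quad j':\Perf R'\to\cA,$$
with kernels $\langle\s\rangle$. An $R$-module $M$ is an $A$-module if and only if
$\Hom_R(\s,M)=0$, and also if and only if $M\otimes_R\s=0$; the same holds for
$R'$.

\begin{defi}
A spectrum is {\it of finite type} if it is bounded below and its integral
homology groups are finitely generated. It is {\it eventually acyclic} if its
integral homology vanishes in all large degrees. A map is an {\it eventual
equivalence} if its cone is eventually acyclic.
\end{defi}

Both of these classes of spectra are thick. By the Hurewicz theorem, a spectrum
that belongs to both of them is finite.

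\begin{lem}\label{lfin}
1. For $L,M\in\Perf R$ the spectrum $\Hom_R(L,M)$ is eventually acyclic, and the
cone of $\Hom_R(L,M)\to\Hom_A(jL,jM)$ is of finite type.

2. For $L',M'\in\Perf R'$ the spectrum $\Hom_{R'}(L',M')$ is of finite type, and
the cone of $\Hom_{R'}(L',M')\to\Hom_A(j'L',j'M')$ is eventually acyclic.

3. For any equivalences $jL\simeq j'L'$ and $jM\simeq j'M'$ the spectrum
$$\Hom_R(L,M)\times_{\Hom_A(jL,jM)}\Hom_{R'}(L',M')$$ is finite.
\end{lem}
\begin{proof}
1,2. It suffices to consider free modules of rank one; for them the assertions are
obvious.

3. By assertions 1 and 2, the projection to the second factor shows that this
spectrum is of finite type, and the projection to the first one shows that it is
eventually acyclic.
\end{proof}

\section{A null compactification of $\s[y]$}\label{sG}

We define null compactifications in \S\ref{sdef}. In \S\ref{sidem} we compute the
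ring generated by an idempotent up to homotopy; in \S\ref{sconstr} we use it to
compactify $R'$.

\subsection{Definition}\label{sdef}

\begin{defi}
A {\it compactification} of $T=T(V)$ is a quotient functor $F:\cP\to\Perf T$ with
$\cP$ proper, together with a finite filtration of $\id_\cP$ whose factors have the
form $X_m\boxtimes Y_m$ for $X_m,Y_m\in\cP$. It is {\it null} if $F$ induces the
zero map on $K_0$.
\end{defi}

\begin{rema}\label{rcomp}
1. $\cP$ is smooth. Hence the {\it origin} $p=F_*\s$ belongs to $\cP$, since all
$\Hom(X,p)=\Hom_T(FX,\s)$ are finite. We have $Fp=\s$ and $\Hom(\ker F,p)=0$, and
$F$ restricts to an equivalence $\langle p\rangle\to\langle\s\rangle$.

2. $F$ has a filtration with factors $X_m\boxtimes FY_m$. So if $F$ is null then
its class in $K_0(\cP\op\otimes\Perf T)$ is zero.
\end{rema}

\subsection{Idempotents up to homotopy}\label{sidem}

Let $H$ be obtained from the free ring on a generator $e$ of degree $0$ by
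attaching a cell $h$ that kills $e^2-e$. Its modules are spectra with an
endomorphism $e$ and a homotopy $e^2\simeq e$.

Let $\Pi$ be the tensor algebra over $\s\times\s$ on two opposite arrows
$\xi,\eta$ of degree $1$. Its modules are quadruples
$(N,N',\ \xi:N[1]\to N',\ \eta:N'[1]\to N)$, with underlying spectrum $N\oplus N'$.
Let $e_1$ be the projection onto $N$. We define $H\to\Pi$ by sending $e$ to $e_1$,
and $h$ to the homotopy $e_1^2\simeq e_1$ that comes from $\s\times\s$, modified by
$\xi+\eta\in\pi_1\Pi$.

\begin{lem}\label{lidem}
$H\to\Pi$ is an equivalence.
\end{lem}
\begin{proof}
Both rings are connective, so we may tensor them with $\z$; we keep the same
notation. The map is then an isomorphism on $\pi_0=\z\times\z$. For $m\in\{0,1\}$
let $\z_m$ be the module $\z$ on which $e$ acts by $m$.

The cell structure of $H$ presents $\z_m\otimes_H\z_n$ as a complex
$\z h\to\z e\to\z$ in degrees $2,1,0$, with differentials $\pm(m+n-1)$ and
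$\pm(m-n)$. For $m=n$ its homology is $\z$ in degree $0$. For $m\neq n$ it is $\z$
in degree $2$, generated by the cycle $[h]\pm[e|e]$ of the bar complex. The groups
$\z_m\otimes_\Pi\z_n$ are the same. In the bar complex of $\Pi$ normalized over
$\z\times\z$ our cycle becomes $[\xi+\eta]$, which is a generator.

So $\z_m\otimes_HM\to\z_m\otimes_\Pi M$ is an equivalence for $M=\z_n$. Hence it is
one for all discrete $\Pi$-modules, and then for all connective ones (use the
Postnikov tower). Taking $M=\Pi$ we obtain $\pi_0H\otimes_H\Cone(H\to\Pi)=0$. This
cone is bounded below; hence it is zero.
\end{proof}

\subsection{The construction}\label{sconstr}

\begin{pr}\label{pG}
There exists a null compactification $G:\cG\to\Perf R'$ with the following
properties.

1. $\cG$ is an admissible subcategory of a proper category with a full exceptional
collection.

2. For the origin $q=G_*\s$ we have $\Hom(q,\ker G)=0$.
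\end{pr}
\begin{proof}
Consider the diagrams of spectra $M_0\rightrightarrows M_1\rightrightarrows M_2$,
with arrows called $s$ and $t$ at each step, together with null-homotopies of the
two composites $st$ and $ts$. Let $P_n$ corepresent $M_n$. The $P_n$ form a full
exceptional collection in the proper category $\cB$ of compact diagrams; so
$\id_\cB$ has a filtration with factors of the form $X\boxtimes Y$. After tensoring
with $\z$ we obtain the ordinary path algebra with the relations $st=ts=0$.

For $n=1,2$ let $Z_n\in\cB$ corepresent the fibre of $s+t:M_{n-1}\to M_n$. In a
diagram belonging to $\{Z_1,Z_2\}^\perp$ we identify all $M_n$ by means of $s+t$.
What remains is a spectrum $M$, two endomorphisms $e,f$ (the two arrows $s$), and
homotopies $e\simeq fe\simeq f$. The pair consisting of $f$ and the composite
homotopy $e\simeq f$ is a contractible choice. So $\{Z_1,Z_2\}^\perp$ is the
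category of $H$-modules, i.e., of $\Pi$-modules by Lemma \ref{lidem}.

Let $E_s,E_t\in\cB$ be the diagrams given by the $\Pi$-modules with
$(N,N')=(\s,0)$ and $(0,\s)$. We claim that
\begin{equation}\label{eorth}
\Hom(E_s,Z_n)=\Hom(E_t,Z_n)=0,\qquad\Hom(E_s,E_s)=\s .
\end{equation}
These spectra are finite, so we may check this over $\z$. There $E_s=(\z,\z,\z)$
with $s=1$ and $t=0$. Its resolution $P_2\to P_1\to P_0$ presents $\Hom(E_s,M)$ as
the complex $M_0\stackrel{t}{\to}M_1\stackrel{s}{\to}M_2$. For $E_t$ one
interchanges $s$ and $t$. Next, $Z_1=(\z,\z,0)$ and $Z_2=(0,\z,\z)$, with $s=1$
and $t=-1$ between the non-zero terms. This gives (\ref{eorth}).

Set $\cG=\cB/E_s$. As $E_s$ is exceptional, $\cG$ is the admissible subcategory
$\cB\cap E_s^\perp$. It contains $Z_1$ and $Z_2$, and inherits a filtration of the
identity functor from $\cB$.

The $\Pi$-module $E_s$ is the cone of the morphism $\xi$ between the corresponding
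(shifted) projective modules. So $\{E_s,Z_1,Z_2\}^\perp$ consists of the
$\Pi$-modules with invertible $\xi$. Such a module is a spectrum $N$ with a map
$N[2]\to N$, i.e., an $R'$-module. We obtain a quotient functor $G:\cG\to\Perf R'$
with kernel $\langle Z_1,Z_2\rangle$.

The image of $P_n$ in $\Perf R'$ corepresents $N\oplus N[1]$. So it is
$R'\oplus R'[-1]$, and $G$ is null. Lastly, $q$ is an extension of $E_s$ by
$E_t[1]$; hence property 2 follows from (\ref{eorth}).
\end{proof}

\section{Changing the degree of the generator}\label{scell}

In \S\ref{striv} we single out the null compactifications that have no Whitehead
torsion. In \S\ref{sblock} we show that they survive certain changes of $V$, and
so obtain one for $R$.

\subsection{Trivializations; simple compactifications}\label{striv}

A {\it null path} for an object $M$ of $\cX$ is a homotopy class of paths from the
point $[M]$ to $0$ in the space $\Omega^\infty K(\cX)$. For an augmented ring
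$\Lambda$ set $\widetilde K(\Lambda)=\Cone(K(\s)\to K(\Lambda))$. A path class from
$[M]$ to $0$ in $\Omega^\infty\widetilde K(\Lambda)$ will be called a
{\it trivialization} of $M\in\Perf\Lambda$. Null paths (or trivializations) for two
terms of a triangle give one for the third term. The kernel of
$K_1(\Lambda)\to\pi_1\widetilde K(\Lambda)$ is $K_1(\s)=\{\pm1\}$.

We will use two constructions.

(i) For a finite spectrum $U$ the module $U\otimes\Lambda$ has a canonical
trivialization. These are compatible with triangles and equivalences of finite
spectra. So (\ref{eres}) gives a trivialization of $\id_{\Perf T}\in\Perf T^e$; we
call it the {\it standard} one.

(ii) Let $M,N\in\Perf T$ have zero classes in $K_0$. A null path for either of them
gives one for $M\boxtimes N$. The pairing of $K$-theory spaces is a map from the
smash product; applying it to the product of the two paths we see that the two
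results coincide. So $M\boxtimes N$ has a {\it canonical null path} that does not
depend on any choices. It is compatible with base change. For $M=U\otimes T$ and
$N=U'\otimes T$ it gives the trivialization of (i).

Now let $F:\cP\to\Perf T$ be a null compactification. Then $\id_{\Perf T}=FF_*$ has
a filtration with factors $FX_m\boxtimes FY_m$, and (ii) gives a null path $t_F$
for $\id_{\Perf T}$.

\begin{defi}
$F$ is {\it simple} if $t_F$ induces the standard trivialization.
\end{defi}

\begin{rema}\label{rsimple}
The compactification $G$ of Proposition \ref{pG} is simple. Indeed, the ring
$R'^e$ is connective and its $\pi_0$ is $\z$. The groups $K_0$ and $K_1$ of a
connective ring are those of its $\pi_0$ (see \cite{Wa}); hence
$\pi_1\widetilde K(R'^e)=0$.
\end{rema}

\subsection{Attaching a block of cells}\label{sblock}

\begin{pr}\label{pblock}
Let $U^\vee\otimes U'\to V\to V'$ be a triangle of finite spectra, where
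$\chi(U)=\chi(U')=0$. Let $F:\cP\to\Perf T(V)$ be a simple null compactification.
Then for some $C\in\cP$ there is a simple null compactification
$F':\cP[C]\to\Perf T(V')$.
\end{pr}
\begin{proof}
Set $T=T(V)$ and $T'=T(V')$. The map $U'\to U\otimes V$ defines a morphism of
$T$-modules $f:U'\otimes T\to U\otimes T$; let $C_T$ be its cone. To extend the
structure of a $T$-module $M$ to $T'$ is to give a null-homotopy of $\Hom_T(f,M)$.
This is the same thing as a section of
$\Hom_T(C_T,M)\to\Hom_T(U\otimes T,M)$.

The classes of $U\otimes T$ and $C_T$ are zero. So by Proposition \ref{pquot}(II1)
the morphism $U\otimes T\to C_T$ is the image of some morphism $Y\to C$ in $\cP$.
Let $Z\subset\cP[C]$ consist of $i(\ker F)$ and the cone of $iY\to iC\to E$. A
triple belongs to $Z^\perp$ if and only if its first component is $F_*M$ for a
$T$-module $M$, and the composite
$$L\to\Hom_T(C_T,M)\to\Hom_T(U\otimes T,M)$$
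is an equivalence. Thus $Z^\perp$ is the category of $T'$-modules. We obtain a
quotient functor $F':\cP[C]\to\Perf T'$ with $F'iX=FX\otimes_TT'$ and
$F'E=U\otimes T'$. We filter $\id_{\cP[C]}$ by means of (\ref{etri}) and the
filtration of $\id_\cP$. Then $F'$ is a null compactification.

It remains to check that $F'$ is simple. The functor $F'{}\op\otimes F'$ sends
(\ref{etri}) to a triangle of bimodules
\begin{equation}\label{efirst}
T'\otimes_TT'\to T'\to F'E\boxtimes F'E^\circ,
\end{equation}
whose first arrow is the multiplication. The path $t_{F'}$ is obtained from the
base change of $t_F$ on the first term and the canonical null path on the third
one. On the other hand, the resolutions (\ref{eres}) for $V$ and $V'$ give a
triangle
\begin{equation}\label{esecond}
T'\otimes_TT'\to T'\to T'\otimes(U^\vee\otimes U'[2])\otimes T'
\end{equation}
with the same first arrow. In it the standard trivialization of the middle term is
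obtained from the base change of the standard one for $T$ and the trivialization
(i) of the third term. As $F$ is simple, it suffices to check that the resulting
equivalence between the third terms of (\ref{efirst}) and (\ref{esecond}) respects
their trivializations.

To this end we introduce an auxiliary grading, in which $U$ has weight $0$ and
$U',V,V'$ have weight $1$. The functor $F'$ sends $iC\to E$ to the retraction
$r:C_T\otimes_TT'\to U\otimes T'$ defined by the tautological null-homotopy of
$f\otimes_TT'$. This is a graded morphism, with cone
$F'E^\circ=U'\otimes T'[2]$. By (\ref{epush}), the triangle (\ref{efirst}) is
obtained by taking vertical cones in the square
$$\begin{CD}
L\otimes(C_T\otimes_TT')@>>>M\otimes_TT'\\ @V{1\otimes r}VV @VVV\\
L\otimes(U\otimes T')@>>>M,
\end{CD}$$
natural in the $T'$-module $M$. Here $L=\Hom_{T'}(U\otimes T',M)$, the lower arrow
is the evaluation, and the upper one is the base change of the $T$-linear map
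$L\otimes C_T\to M$ given by $r$. So this is a square of graded bimodules. The
triangle (\ref{esecond}) is graded also.

Thus our equivalence is a graded one between two free graded $T'^e$-modules
generated in weight $1$. The ring $T'^e$ is non-negatively graded, and its weight
$0$ part is $\s$. So the equivalence is induced by an equivalence of finite
spectra, and therefore respects the trivializations.
\end{proof}

\begin{coro}\label{cP}
There exists a simple null compactification $F:\cP\to\Perf R$, where $\cP$ is
obtained from $\cG$ by finitely many one-point extensions.
\end{coro}
\begin{proof}
The iterated extensions of spectra $U^\vee\otimes U'$ with $\chi(U)=\chi(U')=0$
form a triangulated subcategory of finite spectra. Any finite $N$ is a retract of
its object $(\s\oplus\s[1])^\vee\otimes(N\oplus N[1])$. So by Proposition
\ref{pquot}(I) it contains the fibre $N=\s[2]\oplus\s[-3]$ of the zero map
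$\s[2]\to\s[-2]$.

Choose a filtration $0=N_0\to\dots\to N_l=N$ with factors of this form, and set
$V_m=\Cone(N_m\to\s[2])$. Then $V_0=\s[2]$ and $V_l=\s[-2]$. We start from $G$ (see
Remark \ref{rsimple}) and apply Proposition \ref{pblock} to each of the maps
$V_{m-1}\to V_m$.
\end{proof}

We fix $F$ and $G$ for the rest of the paper, and set $p=F_*\s$, $\cK=\ker F$.

\section{The discrepancy}\label{sdisc}

We do not claim that $\Hom(p,\cK)=0$. In \S\ref{sdiscdef} we define a functor that
measures the failure of this orthogonality; in \S\ref{sdisczero} we compute its
class.

\subsection{Definition}\label{sdiscdef}

For any $\cX$ the rule $(X\boxtimes Y)^\dagger=Y\boxtimes X$ defines an
anti-equivalence of $\cX\op\otimes\cX$ with itself. It commutes with the functors
$a\op\otimes a$. Set $\delta N=N^\dagger[-1]$.

By (\ref{eres}), $\id_{\Perf R}$ is the cone of
$x\boxtimes1-1\boxtimes x:(R\boxtimes R)[-2]\to R\boxtimes R$. The functor $\dagger$
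interchanges the two summands of this morphism. So there is an equivalence
$$\varphi:\delta(\id_{\Perf R})\to\id_{\Perf R}$$
that respects these two-step filtrations and is $\pm1$ on their factors.

Consider the quotient functor
$$\rho=F\op\otimes\id:\cP\op\otimes\Perf R\to\Perf R^e,\qquad\rho N=NF_*,$$
and set $F^!=F\circ\delta(\id_\cP)$. Then $\rho F=\id_{\Perf R}$ and
$\rho F^!=\delta(\id_{\Perf R})$. The map $\Hom(N,F)\to\Hom(\rho N,\rho F)$ is an
equivalence for all $N$, since for $N=X\boxtimes L$ both sides equal
$\Hom_R(L,FX)$. So $\varphi=\rho\theta$ for a morphism $\theta:F^!\to F$.

\begin{defi}
The {\it discrepancy} of $F$ is the object $Q=\Cone\theta$ of
$\ker\rho=\cK\op\otimes\Perf R$.
\end{defi}

For $X\in\cP$ we have $FX\otimes_R\s=\Hom(X,p)^\vee$. Hence for
$N\in\cP\op\otimes\cP$ and $Z\in\Ind\cP$ there is a natural equivalence
\begin{equation}\label{edual}
FN^\dagger Z\otimes_R\s\simeq\Hom(Np,Z);
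\end{equation}
indeed, for $N=X\boxtimes Y$ both sides equal $\Hom(Y,Z)\otimes\Hom(X,p)^\vee$. In
particular,
\begin{equation}\label{eshriek}
F^!Z\otimes_R\s\simeq\Hom(p,Z)[-1].
\end{equation}

\subsection{The class of the discrepancy}\label{sdisczero}

\begin{pr}\label{pzero}
The class of $Q$ in $K_0(\cK\op\otimes\Perf R)$ is zero.
\end{pr}
\begin{proof}
For an object $M$ with an equivalence $\psi:\delta M\to M$ and a null path $t$, we
denote by $\tau(M,\psi,t)\in K_1$ the loop composed of $(\delta t)^{-1}$, $\psi$,
and $t$.

I. {\it Reduction to a torsion.} The objects $F$ and $F^!$ have filtrations with
factors $X_m\boxtimes FY_m$ and $(Y_m\boxtimes FX_m)[-1]$, respectively. Choosing
null paths for all $FY_m$ and $FX_m$ we obtain null paths for $F$ and $F^!$, and
hence for $Q$, in $K(\cP\op\otimes\Perf R)$. By (ii) of \S\ref{striv}, $\rho$ sends
the first two of them to $t_F$ and $\delta t_F$. So it sends the third one to the
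loop $\tau=\tau(\id,\varphi,t_F)$, up to orientation. By the definition of the
boundary map $\partial:K_1(R^e)\to K_0(\ker\rho)$, this means that
$[Q]=\pm\partial\tau$. We will prove that $\tau$ is trivial.

II. {\it The torsion is a sign.} Since $F$ is simple, $t_F$ induces the standard
trivialization. Both this trivialization and its image under $\delta$ come from
the two-step filtrations by free modules, and $\varphi$ is $\pm1$ on the factors.
So $\tau$ vanishes in $\pi_1\widetilde K(R^e)$, i.e., $\tau\in\{\pm1\}$.

III. {\it The sign is positive.} It suffices to check this after applying the
functor $\epsilon:\Perf R^e\to\Perf\q$, $\epsilon N=N(\s)\otimes_R\q$, which
converts $\dagger$ into the linear duality.

Let $B=\Hom(p,p)\otimes\q=\Hom_R(\s,\s)\otimes\q$. Its homology is
$\q\oplus\q[1]$. So $B$ is the $1$-truncation of the free algebra on a generator
$z$ of degree $1$, i.e., $B\simeq\q[z]/(z^2)$. We have
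$\epsilon(\id)=Fp\otimes_R\q=B^\vee$. The resulting identification of
$\epsilon(\delta\,\id)=F^!p\otimes_R\q$ with $B[-1]$ is the one given by
(\ref{eshriek}) for $Z=p$; this is clear from the description of (\ref{edual}) on
the objects $X\boxtimes Y$. Since $\theta$ is a natural transformation, it follows
that $\epsilon\varphi:B[-1]\to B^\vee$ is an equivalence of left $B$-modules.

Let $u$ be a variable of degree $0$. On $K_1(\q)=K_1(\q[u])=\q^*$ both the duality
and the shift act by inversion, so $\delta$ acts identically. Hence over these two
rings $\tau(M,\psi,t)$ does not depend on $t$. Moreover, any two $B$-linear
equivalences $B[-1]\to B^\vee$ differ by a scalar, and a scalar automorphism of $B$
has trivial torsion since $\chi(B)=0$. So we may compute $\epsilon\tau$ using any
one of these equivalences.

Consider the differential graded $\q[u]$-algebra $B_u=\q[u][z]/(z^2)$ with $dz=u$.
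Its $\q[u]$-dual $B_u^\vee$ is the free $B_u$-module generated by the cycle 'the
coefficient of $z$'. This gives a $B_u$-linear equivalence
$\psi_u:B_u[-1]\to B_u^\vee$. The element $\tau(B_u^\vee,\psi_u,t)$ of
$K_1(\q[u])=\q^*$ is a constant. Its value at $u=0$ is $\epsilon\tau$. Its value at
$u=1$ is trivial, since $B_1$ is acyclic.
\end{proof}

\section{Gluing}\label{sglue}

We introduce the two pieces $\cV$ and $\cW$ and estimate their mapping spectra in
\S\ref{spieces}. We glue them in \S\ref{sC}. Properness is proved in
\S\ref{sproper}, and smoothness in \S\ref{ssmooth}.

\subsection{The two pieces}\label{spieces}

Consider the quotient functors $a:\cP\to\cV=\cP/p$ and $b:\cG\to\cW=\cG/q$. Both
$\cV$ and $\cW$ are smooth. The functors $jF$ and $j'G$ induce quotient functors
$v:\cV\to\cA$ and $w:\cW\to\cA$.

For any $\cE$, an object of $\cK\op\otimes\cE$ gives a functor on $\Ind\cP$ that
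vanishes on the image of $F_*$, and in particular on $\Ind\langle p\rangle$. So it
gives a compact functor $\cV\to\cE$, which vanishes on the image of $v_*$. We apply
this to $Q$. It follows that $jF^!$ kills $p$, and so induces a functor
$v^!:\cV\to\cA$. We obtain a triangle $v^!\to v\to jQ$.

\begin{lem}\label{lest}
1. If $Y\in q^\perp$ then $GY$ is an $A$-module. If $X\in p^\perp$ then $F^!X$ is
an $A$-module.

2. For $W,W'\in\cW$ the spectrum $\Hom(W,W')$ is eventually acyclic, and the cone
of $\Hom(W,W')\to\Hom(wW,wW')$ is of finite type.

3. For $X'\in\cP$ the $R$-module $Fa_*aX'$ equals
$$\Psi_RX':=j_*vaX'\times_{j_*jQX'}QX' .$$
For $X,X'\in\cP$ the spectrum $\Hom(aX,aX')$ is of finite type, and the map
$\Hom(aX,aX')\to\Hom_R(FX,\Psi_RX')$ induced by $F$ is an eventual equivalence.
\end{lem}
\begin{proof}
1. The fibre of $Y\to G_*GY$ lies in $\Ind\ker G$. So Proposition \ref{pG}(2) gives
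$\Hom(q,Y)=\Hom_{R'}(\s,GY)$, which yields the first statement. The second one
follows from (\ref{eshriek}).

2. We may assume that $W=bY$ and $W'=bY'$. Consider the triangle
$\Gamma\to Y'\to b_*bY'$, where $\Gamma\in\Ind\langle q\rangle$. By assertion 1,
$G$ sends it to the localization triangle $G\Gamma\to GY'\to j'_*j'GY'$. Since
$\Gamma=G_*G\Gamma$, the square
$$\begin{CD}
\Hom(Y,Y')@>>>\Hom(W,W')\\ @VVV @VVV\\ \Hom_{R'}(GY,GY')@>>>\Hom(wW,wW')
\end{CD}$$
is cartesian. Its upper left term is finite, and we apply Lemma \ref{lfin}(2).

3. Consider the triangle $\Gamma\to X'\to a_*aX'$, where
$\Gamma\in\Ind\langle p\rangle$. We have $Q\Gamma=0$; so $F^!\Gamma=F\Gamma$ belongs
to $\Ind\langle\s\rangle$. By assertion 1, $F^!$ sends our triangle to the
localization triangle of $F^!X'$. In particular, the fibre of
$Fa_*aX'\to Qa_*aX'=QX'$ is an $A$-module. This gives the formula for $Fa_*aX'$.

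Next, $\Gamma=F_*F\Gamma$. So the fibre of $\Hom(X,X')\to\Hom(aX,aX')$ is
$\Hom_R(FX,F^!\Gamma)$, which is of finite type by Lemma \ref{lfin}(1). The map
$\Hom_R(FX,FX')\to\Hom_R(FX,\Psi_RX')$ has the same fibre. Hence the map in
question has the same cone as $\Hom(X,X')\to\Hom_R(FX,FX')$; this cone is
eventually acyclic.
\end{proof}

The next lemma plays the role of the separatedness of the projective line.

\begin{lem}\label{lsep}
The functors $v_*w:\Ind\cW\to\Ind\cV$ and $w_*v^!:\Ind\cV\to\Ind\cW$ are compact.
\end{lem}
\begin{proof}
The classes of $G$, $F$, and $F^!$ are zero (see Remark \ref{rcomp}(2); the same
argument applies to $F^!$). So by Proposition \ref{pquot}(II1,2) there exist
functors $\Lambda:\cG\to\Perf R$ and $\Lambda',\Lambda'':\cP\to\Perf R'$ such that
$$j\Lambda\simeq j'G,\qquad j'\Lambda'\simeq jF,\qquad j'\Lambda''\simeq jF^! .$$

We have $v_*w=aNb_*$, where
$N=F_*j_*j'G\simeq F_*j_*j\Lambda\simeq\Lambda'_*j'_*j'G$. Let
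$N_0=F_*\Lambda\times_N\Lambda'_*G$. The cone of $N_0\to N$ is the sum of
$$N_1=\Cone(F_*\Lambda\to F_*j_*j\Lambda)\quad\text{and}\quad
N_2=\Cone(\Lambda'_*G\to\Lambda'_*j'_*j'G).$$
The values of $N_1$ lie in $\Ind\langle p\rangle$; so $aN_1=0$. By Lemma
\ref{lest}(1), $N_2b_*=0$. Therefore $v_*w=aN_0b_*$. For $X\in\cP$ and $Y\in\cG$
the spectrum
$$\Hom(X,N_0Y)=\Hom_R(FX,\Lambda Y)\times_{\Hom_A(jFX,j'GY)}
\Hom_{R'}(\Lambda'X,GY)$$
is finite by Lemma \ref{lfin}(3). Since $\cP$ and $\cG$ are smooth, $N_0$ is
compact. Hence $v_*w$ is compact also.

Similarly, $w_*v^!=bNa_*$ for $N=G_*j'_*jF^!$. Here we take
$N_0=G_*\Lambda''\times_N\Lambda_*F^!$; it is compact by Lemma \ref{lfin}(3). The
cone of $G_*\Lambda''\to N$ takes values in $\Ind\langle q\rangle$. The cone of
$\Lambda_*F^!\to N$ vanishes on $p^\perp$ by Lemma \ref{lest}(1). So
$w_*v^!=bN_0a_*$.
\end{proof}

\subsection{The category $\cC$}\label{sC}

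Set $\cE=\cW\times_\cA\Perf R$. By Proposition \ref{pquot}(II2), the projection
$\cK\op\otimes\cE\to\cK\op\otimes\Perf R$ is a quotient functor. So by Propositions
\ref{pzero} and \ref{pquot}(II1), $Q$ lifts to some
$$\Phi\in\cK\op\otimes\cE .$$
The other component of $\Phi$ is a compact functor $\tq:\cV\to\cW$ such that
$w\tq\simeq jQ$ and $\tq v_*=0$. We obtain a transformation $\sigma:v\to w\tq$ with
fibre $v^!$. Define $\Psi:\Ind\cV\to\Ind\cW$ by
$$\Psi X=w_*vX\times_{w_*w\tq X}\tq X .$$
Then $w\Psi=v$, and there is a triangle
\begin{equation}\label{epsi}
w_*v^!\to\Psi\to\tq .
\end{equation}

\begin{defi}
Let $\widehat\cC$ consist of the triples $Z=(X,W,s)$, where $X\in\Ind\cV$,
$W\in\Ind\cW$, and $s:W\to\Psi X$ is a morphism such that $ws$ is an equivalence.
Let $\cC\subset\widehat\cC$ consist of the triples with $X\in\cV$ and $W\in\cW$. We
set $\pi Z=X$ and $\omega Z=W$.
\end{defi}

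Colimits in $\widehat\cC$ are computed componentwise, and
\begin{equation}\label{ehom}
\Hom(Z,Z')=\Hom(X,X')\times_{\Hom(W,\Psi X')}\Hom(W,W').
\end{equation}
In other words, an object of $\cC$ is an $X\in\cV$ together with a lift
$W\to\tq X$ of $\sigma_X$. Denoting categories of arrows by $\Arr$, we thus have
\begin{equation}\label{epull}
\cC=\cV\times_{\cA'}\Arr\cW,\qquad\text{where }\cA'=\Arr\cA\times_\cA\cW
\end{equation}
(the last product is taken with respect to the target of an arrow).

\begin{lem}\label{lC}
1. $\widehat\cC=\Ind\cC$.

2. $\pi_*X=(X,\Psi X,\id)$ and $\omega_*W=(v_*wW,\,W,\,W\to w_*wW)$.

3. $\pi:\cC\to\cV$ is a quotient functor, $\omega$ identifies its kernel with
$\ker w$, and $v\pi\simeq w\omega$.
\end{lem}
\begin{proof}
1. The objects of $\cC$ are compact by (\ref{ehom}). Let $Z=(X,W,s)$ be right
orthogonal to $\cC$; we must show that $Z=0$. The fibre of $s$ lies in
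$\Ind\ker w$. Since $Z$ is orthogonal to $(0,K,0)$ for all $K\in\ker w$, this fibre
is zero. So $\Hom(Z',Z)=\Hom(\pi Z',X)$ for all $Z'$.

Now let $X_0\in\cV$ and $X_1=X_0\oplus X_0[1]$. By Proposition \ref{pquot}(II1),
$\sigma_{X_1}$ lifts to a morphism $W_1\to\tq X_1$ in $\cW$. Hence $X_1\in\pi(\cC)$,
and $\Hom(X_0,X)=0$. Thus $X=0$, and $W=\Psi X=0$.

2. Since $\tq v_*=0$, we have $\Psi v_*=w_*$. So the second triple is well defined.
Both adjunctions are now immediate from (\ref{ehom}).

3. $\pi_*$ is fully faithful. As we have seen in the proof of assertion 1, its
image is the right orthogonal of the objects $(0,K,0)$, $K\in\ker w$. The rest is
clear.
\end{proof}

\subsection{Properness}\label{sproper}

\begin{theo}\label{tproper}
$\cC$ is proper.
\end{theo}
\begin{proof}
Let $Z=(X,W,s)$ and $Z'=(X',W',s')$ belong to $\cC$. Adding shifted copies of these
objects, we may assume that $X$ and $X'$ come from objects of $\cP$; we denote the
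latter by the same letters. Let $D=\Hom_\cV(X,X')$.

I. {\it $\Hom(Z,Z')$ is of finite type.} By Lemma \ref{lest}(3), $D$ is of finite
type. Let $W''\in\cW$ be the fibre of $W'\to\tq X'$; then $wW''=v^!X'$. By
(\ref{epsi}), the cone of $s'$ is the cone of $W''\to w_*wW''$. So the cone of
$\Hom(W,W')\to\Hom(W,\Psi X')$ is of finite type by Lemma \ref{lest}(2). It remains
to apply (\ref{ehom}).

II. {\it $\Hom(Z,Z')$ is eventually acyclic.} By Lemma \ref{lest}(2), $\Hom(W,W')$
is eventually acyclic. So by (\ref{ehom}) we must prove that
$$\alpha:D\to\Hom(W,\Psi X')$$
is an eventual equivalence. By Lemma \ref{lest}(3) we know this for the similarly
defined map $\alpha_R:D\to\Hom_R(FX,\Psi_RX')$. Let us compare the two maps.

Both targets receive a map from $D_A=\Hom(vX,v^!X')$. The cones of these maps are
$\Hom(W,\tq X')$ and $\Hom_R(FX,QX')$; so they are eventual equivalences.

By Lemma \ref{lfinrank}, the map $D\to\Hom_\cE(\Phi X,\Phi X')$ factors through a
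finite spectrum. Let $D^\circ$ be the fibre of the map from $D$ to this spectrum;
then $D^\circ\to D$ is an eventual equivalence. On $D^\circ$ the maps induced by
$\tq$ and by $Q$ have null-homotopies, and these give the same null-homotopy of the
map induced by $w\tq\simeq jQ$. By the naturality of $\sigma$, the latter
null-homotopy lifts $v:D^\circ\to\Hom(vX,vX')$ to a map $\beta:D^\circ\to D_A$. By
the definitions of $\Psi$ and $\Psi_R$, the restrictions of both $\alpha$ and
$\alpha_R$ to $D^\circ$ are the composites of this $\beta$ with the maps from $D_A$
mentioned above. Since $\alpha_R$ is an eventual equivalence, $\beta$ is one; hence
so is $\alpha$.

By I and II, $\Hom(Z,Z')$ is finite.
\end{proof}

\subsection{Smoothness}\label{ssmooth}

\begin{theo}\label{tsmooth}
$\cC$ is smooth.
\end{theo}
\begin{proof}
First we check that for any category $\cY$ an object $M$ of $\Ind(\cC\otimes\cY)$
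is compact whenever $\pi M$ and $\omega M$ are. Its image in
$\Ind(\Arr\cW\otimes\cY)$ is the arrow $\omega M\to\tq\pi M$. This arrow is compact
since both of its ends are. So the images of $M$ in all three terms of
(\ref{epull}), tensored by $\cY$, are compact. Now, $\Hom(M,M')$ is the fibre
product of the mapping spectra between these images. Indeed, this holds for the
tensor products of objects of $\cC$ and $\cY$; it extends to all $M'$ and then to
all $M$ by passing to colimits. Therefore $\Hom(M,-)$ commutes with filtered
colimits.

The same argument applies to $\cC\op$. Using it in both variables, we see that
$\id_\cC$ is compact provided that $\pi\pi_*$, $\omega\omega_*$, $\pi\omega_*$, and
$\omega\pi_*$ are. By Lemma \ref{lC}(2), these functors are $\id_\cV$, $\id_\cW$,
$v_*w$, and $\Psi$. The first two are compact since $\cV$ and $\cW$ are smooth. The
third one is compact by Lemma \ref{lsep}. The fourth one is compact by the same
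lemma and (\ref{epsi}), since $\tq$ is compact.
\end{proof}

\section{The invariants of $\cC$; consequences}\label{sinv}

In \S\ref{scomp} we complete the proof of the theorem stated in the introduction.
In \S\ref{scons} we list some of its consequences.

\subsection{Hochschild homology and $K_{-1}$}\label{scomp}

\begin{theo}\label{tmain}
Let $k$ be a field.

1. $\HH_n(\cC_k)\cong k$ for $n=\pm1$, and $\HH_n(\cC_k)=0$ for $|n|\ge2$.

2. The class of $A$ defines an element of $K_{-1}(\cC)$ whose image in
$K_{-1}(\cC_k)$ has infinite order.
\end{theo}
\begin{proof}
Consider the squares
$$\begin{CD}\cP@>a>>\cV\\ @VFVV @VVvV\\ \Perf R@>j>>\cA\end{CD}\qquad\quad
\begin{CD}\cG@>b>>\cW\\ @VGVV @VVwV\\ \Perf R'@>j'>>\cA\end{CD}\qquad\quad
\begin{CD}\cC@>\pi>>\cV\\ @V\omega VV @VVvV\\ \cW@>w>>\cA.\end{CD}$$
In each of them the horizontal arrows are quotient functors, and the left arrow
identifies their kernels. So by Proposition \ref{pquot}(II2,3) they give
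Mayer--Vietoris sequences for $K_*(-)$, $K_*((-)_k)$, and $\HH_*((-)_k)$. Let $I_*$
denote either of the last two theories.

The rings $k[x]$, $k[y]$, and $k[x^{\pm1}]$ have generators of even degree. So by
(\ref{eres}) and localization their Hochschild homology consists of functions and
$1$-forms, where $\deg dx=-1$ and $\deg dy=3$. In particular,
$\HH_n(k[x])\to\HH_n(k[x^{\pm1}])$ is bijective for $n\le0$, and $\HH_n(k[y])=0$ for
$n<0$. Besides, $\HH_0(k[x^{\pm1}])=k$; and $K_0(k[x^{\pm1}])=\z$ since
$k[x^{\pm1}]$ is an evenly graded field. In both cases $I_0(\cA)$ is generated by
the class of $A$. So $I_0(j)$ and $I_0(j')$ are surjective.

By Proposition \ref{pG}(1) and Corollary \ref{cP}, the Hochschild homology of
$\cG_k$ and $\cP_k$ is concentrated in degree $0$. For the same reason $I_0(\cG)$
and $I_0(\cP)$ are spanned by the classes of objects of $\cG$ and $\cP$. Since $F$
and $G$ are null, $I_0(F)=0$ and $I_0(G)=0$.

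Let $\gamma\in I_0(\cV)$. Its image in $I_0(\cA)$ comes from $I_0(\Perf R)$. So the
first square shows that $\gamma$ comes from $I_0(\cP)$; hence $v\gamma=0$. In the
same way the second square gives $I_0(w)=0$. Therefore the boundary map
$I_0(\cA)\to I_{-1}(\cC)$ of the third square is injective. This proves
assertion 2.

For $n<0$ the first square gives $\HH_n(\cV_k)=0$, and the second one shows that
$\HH_n(\cW_k)\to\HH_n(\cA_k)$ is bijective. So the third square gives
$\HH_{-1}(\cC_k)\cong\HH_0(\cA_k)=k$ and $\HH_n(\cC_k)=0$ for $n\le-2$. Lastly,
$\cC_k$ is smooth and proper by Theorems \ref{tproper} and \ref{tsmooth}. Hence
$\HH_n(\cC_k)$ is dual to $\HH_{-n}(\cC_k)$; see \cite{Sh}.
\end{proof}

\subsection{Some consequences}\label{scons}

\begin{coro}
1. For any $m\ge1$ there is a smooth and proper category over $\s$ whose
topological Hochschild homology has non-zero rational homology in degrees $m$ and
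$-m$.

2. Over no field $k$ is $\cC_k$ an admissible subcategory of $\Perf X$ for a smooth
variety $X$.

3. Neither $\cC$ nor any of the $\cC_k$ has a bounded $t$-structure.

4. Let $\mathcal U$ be the universal localizing invariant of \cite{BGT}. No
triangulated subcategory of its target has a weight structure (in the sense of
\cite{Bo}) whose heart contains $\mathcal U(\cX)$ for all smooth and proper $\cX$.
\end{coro}
\begin{proof}
1. Take $\cC^{\otimes m}$. We have $\THH(\cC)\otimes\q=\HH(\cC_\q)$, and it remains
to apply the K\"unneth formula.

2. Otherwise $K_{-1}(\cC_k)$ would be a direct summand of $K_{-1}(X)=0$.

3. By \cite{AGH}, $K_{-1}$ vanishes for any category with a bounded $t$-structure.

4. By the orthogonality axiom of weight structures, there are no non-zero
morphisms $M\to N[1]$ for $M$ and $N$ in the heart. On the other hand, the group of
morphisms $\mathcal U(\Perf\s)\to\mathcal U(\cC)[1]$ is $K_{-1}(\cC)$, by the
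corepresentability theorem of \cite{BGT}.
\end{proof}

\begin{rema}
1. The dimensions of $\HH_n(\cC_k)$ for $n\ne0$ are those of an elliptic curve,
although there is no elliptic curve over $\z$. Yet here $\HH_{-1}(\cC_k)$ is spanned
by the Chern character of an element of $K_{-1}$; this cannot happen for a smooth
variety.

2. It is only for $\cP$ that the orthogonality of Proposition \ref{pG}(2) was
unavailable. If $Q$ were zero, then $\cC$ would simply be the fibre product
$\cV\times_\cA\cW$.
\end{rema}

\begin{thebibliography}{99}

\bibitem{AGH} B. Antieau, D. Gepner, J. Heller, K-theoretic obstructions to bounded
$t$-structures, Invent. Math. 216 (2019).

\bibitem{Bl} A. Blanc, Topological K-theory of complex noncommutative spaces,
Compos. Math. 152 (2016).

\bibitem{BGT} A. Blumberg, D. Gepner, G. Tabuada, A universal characterization of
higher algebraic K-theory, Geom. Topol. 17 (2013).

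\bibitem{Bo} M.V. Bondarko, Weight structures vs. $t$-structures; weight
filtrations, spectral sequences, and complexes (for motives and in general),
J. K-Theory 6 (2010).

\bibitem{BD} I. Burban, Yu. Drozd, Tilting on non-commutative rational projective
curves, Math. Ann. 351 (2011).

\bibitem{CDH} B. Calm\`es, E. Dotto, Y. Harpaz, F. Hebestreit, M. Land, K. Moi,
D. Nardin, T. Nikolaus, W. Steimle, Hermitian K-theory for stable
$\infty$-categories II: cobordism categories and additivity, arXiv:2009.07224.

\bibitem{Ef} A.I. Efimov, Wall finiteness obstruction for DG categories, preprint,
2023.

\bibitem{Fo} J.-M. Fontaine, Il n'y a pas de vari\'et\'e ab\'elienne sur $\z$,
Invent. Math. 81 (1985).

\bibitem{HKP} A. Hochenegger, M. Kalck, D. Ploog, Spherical subcategories in
algebraic geometry, Math. Nachr. 289 (2016).

\bibitem{Ku} A. Kuznetsov, A simple counterexample to the Jordan--H\"older property
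for derived categories, arXiv:1304.0903.

\bibitem{Ma} A. Mathew, Kaledin's degeneration theorem and topological Hochschild
homology, arXiv:1710.09045.

\bibitem{Ne} A. Neeman, The connection between the K-theory localization theorem of
Thomason, Trobaugh and Yao and the smashing subcategories of Bousfield and Ravenel,
Ann. Sci. \'Ec. Norm. Sup. 25 (1992).

\bibitem{Or} D. Orlov, Smooth and proper noncommutative schemes and gluing of DG
categories, Adv. Math. 302 (2016).

\bibitem{PS} J. Pascaleff, N. Sibilla, Fukaya categories of higher-genus surfaces
and pants decompositions, preprint, 2021.

\bibitem{Sh} D. Shklyarov, Hirzebruch--Riemann--Roch-type formula for DG algebras,
Proc. London Math. Soc. 106 (2013).

\bibitem{Ta} G. Tamme, Excision in algebraic K-theory revisited, Compos. Math. 154
(2018).

\bibitem{Th} R.W. Thomason, The classification of triangulated subcategories,
Compos. Math. 105 (1997).

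\bibitem{Wa} F. Waldhausen, Algebraic K-theory of topological spaces I, Proc.
Sympos. Pure Math. 32, part 1 (1978).

\end{thebibliography}
\end{document}
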